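\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{thm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cent}{\mathfrak{z}}
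\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\pd}{\partial}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Opb}{\overline{\mathrm{Op}}}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\str}{str}

\title{Quantization of the Hitchin system for $\GL(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the global differential operators, twisted by the critical level, on the moduli stack of stable vector bundles of rank $m|n$ over a curve of genus at least three. They form a commutative algebra, isomorphic to the ring of regular functions on a normal variety of rational pseudo-differential operators on the curve. This extends a theorem of Beilinson and Drinfeld to the supergroup $\GL(m|n)$.

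The operators given by the quantum Berezinian generate this algebra after localization at a resultant. Unlike in the even case, the Feigin--Frenkel center need not generate it: this already fails for $\GL(1|1)$ on a plane quartic.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective curve of genus $g\geq2$ and $G$ a simply connected simple group. A.~Beilinson and V.~Drinfeld \cite{BD} proved that the critically twisted differential operators on the moduli stack of $G$-bundles form a commutative algebra, namely the ring of functions on opers for the Langlands dual group. This quantizes Hitchin's integrable system \cite{Hi} and underlies their construction of Hecke eigensheaves. The operators come from the center of the affine vertex algebra at the critical level \cite{FF}. Their symbols exhaust the functions on the cotangent bundle, so there are no others.

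For $\GL(m|n)$, the known results are local or concern the projective line. A.~Molev and E.~Ragoucy \cite{MR} constructed central elements from a quantum Berezinian. These are known to generate the center for $\gl_{1|1}$ \cite{MM}, for $\gl_{2|1}$ \cite{AN} and, by recent work of D.~Adamovi\'c, B.~Feigin and S.~Nakatsuka, for $\gl_{m|1}$ \cite{AFN}. Ratios of differential operators appear in the Bethe ansatz for the Gaudin model \cite{HMVY}. A.~Zeitlin \cite{Z} described Higgs bundles for $\GL(1|1)$, studied the Hitchin system on $\mathbb P^1$, and pointed to $\GL(m|n)$ as the next case. To our knowledge, the global differential operators in higher genus have not been determined for any $m,n\geq1$.

We determine them here. For $m\geq n\geq1$, let $\Op=\Op_{m|n}(X)$ be the scheme of monic pseudo-differential operators on $X$ which have regular coefficients and are, in lowest terms, a ratio of differential operators of orders $m$ and $n$ (Definition \ref{def:op}). Let $\cM$ be the stack of bundles of rank $m|n$ whose even and odd parts are stable, non-isomorphic and of a fixed common slope. Some unequal slopes are also allowed, see \S\ref{sec:moduli}. Let $\cL$ be the line bundle of critical level on $\cM$.

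\begin{thm}[Theorems \ref{thm:normal} and \ref{thm:main}, Proposition \ref{prop:quartic}]
Let $g\geq3$, and let $X$ be non-hyperelliptic if $m=n=1$.
\begin{enumerate}
\item $\Op$ is a normal irreducible variety of dimension $(m^2+n^2)(g-1)+2$.
\item There is an isomorphism of algebras
\[
\Gamma(\cM,\cD_\cL)\simeq\cO(\Op),
\]
under which the quantum Berezinian corresponds to the universal operator on $\Op$.
\item For $m=n=1$ and $g=3$, the operators coming from the Feigin--Frenkel center form a proper subalgebra.
\end{enumerate}
\end{thm}

By (3), the argument of \cite{BD} cannot work as it stands. We replace it by a comparison of growth rates, which does not require a description of the center. The even and odd spectral curves meet in $2k$ points, where $k=mn(g-1)$. For a suitable filtration, the symbols of differential operators are endomorphisms of the $k$-th exterior power of a bundle of rank $2k$. This bounds the growth of $\Gamma(\cM,\cD_\cL)$ by $\binom{2k}{k}$ times that of the ring of functions on the Hitchin base (\S\ref{sec:diff}). On the other side, a point of $\Op$ has $k$ apparent singularities, which select $k$ of the $2k$ points in the classical limit. This gives the same number as a lower bound for $\cO(\Op)$ (\S\ref{sec:degen}). The Berezinian and a division argument embed the second algebra in the first, and the normality of $\Op$ then forces equality (\S\ref{sec:main}).

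The presentation of $\Op$ by flat bundles with two sections in \S\ref{sec:opers} is the usual realization of a transfer function by its Hankel matrix. Its local counterpart for $n=1$ is the description of the center by invariants of a pair of fields in \cite{A,AN}; see also the conjectures in \cite[\S8]{AFN}.

We do not treat bundles with odd automorphisms, nor the higher cohomology of $\cD_\cL$. We also leave open whether the center generates all global operators when $m>n$.

\section{Super opers}\label{sec:opers}

The assumptions of the Main Theorem are in force throughout. Let $\omega$ be the canonical bundle of $X$, fix a square root $\omega^{1/2}$, and set
\[
r=m-n,\quad \nu=\frac{r+1}2,\quad k=mn(g-1),\quad N=\binom{2k}{k},\quad \delta=(m^2+n^2)(g-1)+2.
\]

\subsection{Definition}
For a commutative algebra $R$, consider pseudo-differential operators $L\colon\omega^{1-\nu}\to\omega^\nu$ on $X_R$ which in a local coordinate have the form
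\[
L=\pd^r+L_1\pd^{r-1}+L_2\pd^{r-2}+\cdots.
\]
Let $\res$ denote the coefficient of $\pd^{-1}$, and put $h_{ij}=\res(\pd^iL\pd^j)$ for $i,j\geq0$. Then
\begin{equation}\label{eq:hankel}
h_{ij}=L_{r+1+i+j}+(\text{derivatives of earlier coefficients}),\qquad h_{ij}'=h_{i+1,j}-h_{i,j+1}.
\end{equation}
The $h_{ij}$ form the matrix of the pairing $(A_1,A_2)\mapsto\res(A_1LA_2)$ on differential operators, in bases which transform triangularly. Hence the vanishing of all minors of a given size does not depend on the coordinate, and
\[
\Delta(L)=\det(h_{ij})_{0\leq i,j<n}
\]
is a global section of $\omega^{mn}$. We call it the \emph{resultant} of $L$.

\begin{definition}\label{def:op}
$\Opb$ is the affine scheme of all $L$ for which the minors of size $n+1$ of $(h_{ij})$ vanish. $\Op\subset\Opb$ is the open subscheme on which $\Delta(L)\in H^0(X,\omega^{mn})$ is non-zero.
\end{definition}

For $x\in X$ we write $\Op_x$ for the affine open subscheme $\Delta(x)\neq0$.

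\subsection{Flat bundles}
Let $\cP$ be the affine space of monic differential operators $\omega^{1-\nu}\to\omega^\nu$ of order $r$. It has dimension $r^2(g-1)+1$ if $r>0$, and it is a point if $r=0$. Let $Y$ be the moduli space of quadruples $(V,\nabla,\xi,\eta)$, where $(V,\nabla)$ is a bundle of rank $n$ with a connection and
\[
\xi\in H^0(V\otimes\omega^\nu),\qquad \eta\in H^0(V^*\otimes\omega^\nu).
\]
We require that the Wronskian $\Wr(\xi)=\xi\wedge\nabla\xi\wedge\dots\wedge\nabla^{n-1}\xi\in H^0(\det V\otimes\omega^{mn/2})$ be non-zero, and likewise $\Wr(\eta)$. Such quadruples have no automorphisms. They exist: take for $V$ a sum of $n$ distinct flat line bundles, chosen over the theta divisor if $r=0$.

\begin{proposition}\label{prop:flat}
The formula $L=L_++\xi\nabla^{-1}\eta$ defines an isomorphism $\cP\times Y\simeq\Op$.
\end{proposition}
\begin{proof}
For such an operator, $h_{ij}=(-1)^j\langle\nabla^i\xi,\nabla^j\eta\rangle$. So the minors of size $n+1$ vanish and $\Delta=\pm\Wr(\xi)\Wr(\eta)$.

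Conversely, let $L\in\Op(R)$, and let $L_+$ be its differential part. On each geometric fiber of $X_R$, the ideal of minors of size $n$ is non-zero and, by \eqref{eq:hankel}, stable under differentiation. It is therefore the unit ideal. Hence the rows of $(h_{ij})$ span a locally free module $V$ of rank $n$, compatibly with base change. Intrinsically, $V$ is the left $\cD_X$-module generated by $L$ among pseudo-differential operators modulo differential ones. It thus has a connection, the class of $L$ gives $\xi$, and $\res$ gives $\eta$.

The same argument with differential ideals shows that a section with non-zero Wronskian generates a flat bundle as a $\cD_X$-module. Hence the two constructions are mutually inverse.
\end{proof}

Let $F$ be a field and $L\in\Op(F)$. The divisor $D$ of $\Wr(\xi)$ has degree $k$, because $\deg V=0$. Let $\widehat Q$ be the monic operator of order $n$ with rational coefficients which annihilates $\xi$. Then $\widehat P=\widehat QL$ is a differential operator. In a local coordinate, write
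\[
\widehat P=\pd^m+\sum_{i=1}^m a_i\pd^{m-i},\qquad \widehat Q=\pd^n+\sum_{i=1}^n b_i\pd^{n-i},\qquad L=\widehat Q^{-1}\widehat P.
\]
Each $b_i$ is a regular function divided by $\Wr(\xi)$, so the poles of all $a_i$ and $b_i$ are bounded by $D$. The $b_i$ are also the solution of the linear system
\begin{equation}\label{eq:cramer}
\sum_{i=1}^nb_ih_{n-i,j}=-h_{nj}\qquad(0\leq j<n),
\end{equation}
whose determinant is $\pm\Delta$.

\begin{lemma}\label{lem:dim}
Every irreducible component of $\Op$ has dimension at least $\delta$. If all of them have dimension $\delta$, then $\Op$ is a local complete intersection.
\end{lemma}
\begin{proof}
The stack of flat bundles of rank $n$ is a local complete intersection of pure dimension $2n^2(g-1)+1$ \cite[\S2.11]{BD}, \cite[\S11]{Si}. Locally on it, represent $R\Gamma(V\otimes\omega^\nu)$ by a map of vector bundles $f\colon K^0\to K^1$. Then $\xi$ is a point of $K^0$ subject to $\operatorname{rk}K^1$ equations, and $\operatorname{rk}K^0-\operatorname{rk}K^1=nr(g-1)$. The same holds for $\eta$. For $r>0$ the expected dimension of $\cP\times Y$ is therefore
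\[
(2n^2+2nr+r^2)(g-1)+2=\delta.
\]
For $r=0$, Serre duality lets us write the equations as $f\xi=0$ and $f^t\eta=0$. Since $\langle\eta,f\xi\rangle=\langle f^t\eta,\xi\rangle$ and $\eta\neq0$, one equation is locally redundant. The expected dimension is again $\delta$.
\end{proof}

\section{Degeneration to the Hitchin base}\label{sec:degen}

\subsection{Spectral curves}
Regard $\B_j=\bigoplus_{i=1}^jH^0(\omega^i)$ as the space of monic polynomials of degree $j$ in the fiber coordinate $p$ of $T^*X$, with weight $i$ on $H^0(\omega^i)$. The Hitchin base $\B=\B_m\times\B_n$ has dimension $\delta$. Let $\beta$ be the inverse of the product of the weights of its coordinates. Then
\[
\dim\cO(\B)_{\leq l}\sim\beta\,l^\delta/\delta!,
\]
and $\cO(1)$ has degree $\beta$ on the weighted projective space $\mathbb P(\B)$. For $(P,Q)\in\B$, let $\Sigma_P,\Sigma_Q\subset T^*X$ be the spectral curves and $Z=\Sigma_P\cap\Sigma_Q$. We fix $x_1,x_2\in X$ such that
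\begin{equation}\label{eq:twopoints}
H^0(\omega^i)\to\omega^i_{x_1}\oplus\omega^i_{x_2}\quad\text{is surjective for all }i\geq1.
\end{equation}

\begin{lemma}\label{lem:spectral}
There are non-empty conic open subsets $\B^\sharp\subset\B^\flat\subset\B$ with the following properties.
\begin{enumerate}
\item The complement of $\B^\flat$ has codimension at least two. Over $\B^\flat$, the curve $\Sigma_Q$ is reduced, and $Z$ is a finite subscheme of its smooth locus which is reduced apart from at most one double point.
\item Over $\B^\sharp$, both curves are smooth and $Z$ consists of $2k$ points with distinct images in $X$. Distinct $k$-element subsets of $Z$ are not linearly equivalent on $\Sigma_Q$. These subsets form a connected \'etale cover $\B^\sharp_k\to\B^\sharp$ of degree $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every $Q$, restriction is a surjective affine map from $\B_m$ onto
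\[
H^0(\Sigma_Q,\omega^m)=\bigoplus_{i<n}p^iH^0(X,\omega^{m-i}).
\]
By our assumptions, $\omega^m$ is very ample on $X$, and $\omega^{m-1}$ is globally generated. So this linear system embeds $\Sigma_Q$, and $Z$ is a hyperplane section of degree $2k$.

(1) It suffices to check the conditions at the generic point of each prime divisor in $\B$. If the divisor dominates $\B_n$, then $\Sigma_Q$ is smooth. The claim follows because a general tangent hyperplane to a smooth curve has a single point of tangency, of contact order two. Otherwise $P$ is general and $Q$ is general in a divisor of $\B_n$. By \eqref{eq:twopoints}, the discriminant of $Q$ vanishes identically only in codimension at least two. So $\Sigma_Q$ is reduced, and Bertini's theorem applies.

(2) For general $Q$, the monodromy group of $Z$ is the full symmetric group \cite[Ch.~III, \S1]{ACGH}. This gives connectedness. If two points of a general $Z$ had the same image in $X$, then all would, which is impossible since $2k>n$.

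Suppose that $D_1\sim D_2$ for distinct $k$-element subsets of a general $Z$. Choose $q\in D_1\setminus D_2$ and $q'\in D_2\setminus D_1$. Applying the transposition of $q$ and $q'$ and subtracting, we get $2q\sim2q'$. A curve of genus at least two has only finitely many such pairs, and a general $Z$ avoids them.
\end{proof}

\subsection{Classical limit}
Let $\bY\to\mathbb A^1$ be the moduli space of tuples $(\hbar,V,\nabla,\xi,\eta)$, where now $\nabla$ is an $\hbar$-connection, $\deg V=0$ and $\Wr(\xi)\neq0$. No condition is put on $\eta$. The map
\begin{equation}\label{eq:rescale}
(\hbar;V,\nabla,\xi,\eta)\mapsto(\hbar,V,\hbar\nabla,\xi,\hbar^{r+1}\eta)
\end{equation}
is an open embedding of $\Gm\times Y$ into $\bY$. On the fiber $\bY_0$ over $\hbar=0$, the connection becomes a Higgs field $\phi$. We map $\bY_0\times\B_r$ to $\B$ by
\[
Q=\det(p-\phi),\qquad P/Q=P_0+\langle(p-\phi)^{-1}\xi,\eta\rangle\qquad(P_0\in\B_r).
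\]

\begin{lemma}\label{lem:classical}
The space $\bY_0\times\B_r$ is smooth of dimension $\delta$ over $\B^\flat$. Over $\B^\sharp$ it is isomorphic to $\B^\sharp_k$, and the divisor of $\Wr(\xi)$ is the image in $X$ of the corresponding subset of $Z$.
\end{lemma}
\begin{proof}
By the spectral correspondence \cite{BNR}, $V\otimes\omega^\nu$ is the direct image of a torsion-free sheaf $\cN$ on $\Sigma=\Sigma_Q$. The section $\xi$ is a generically bijective map $\cO_\Sigma\to\cN$, and its determinant over $X$ is $\Wr(\xi)$. By duality for $\Sigma\to X$, the section $\eta$ is a map $\cN\to\omega^m|_\Sigma$. The composite is $P|_\Sigma$.

Over $\B^\flat$ we thus have $\cO_\Sigma\subset\cN\subset\cO_\Sigma(Z)$, so $\cN=\cO_\Sigma(D')$ for a subdivisor $D'\leq Z$. The condition $\deg V=0$ means $\deg D'=k$. The same description holds in families, since a flat deformation of a line bundle is a line bundle. Also, $P_0$ is the quotient of $P$ by $Q$. Therefore our space is the relative scheme of subdivisors of $Z$ of degree $k$.

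This scheme is \'etale over $\B^\flat$, except where $D'$ contains the double point of $Z$ exactly once. There it has a local equation $y^2=f(P,Q)$. We have $df\neq0$, as one sees by adding to $P$ a section which does not vanish at the double point.
\end{proof}

Let $L\in\Op(F)$, and let $v$ be a discrete valuation of $F$ which is trivial on $\C$. Extend it to $F(X)$ by $v(\sum c_j\otimes f_j)=\min v(c_j)$ for linearly independent $f_j\in\C(X)$. Write $\widehat P$ and $\widehat Q$ in a fixed non-constant coordinate $t\in\C(X)$, and set
\[
\hgt(v)=\max_i\{0,\ -v(a_i)/i,\ -v(b_i)/i\}.
\]

\begin{lemma}\label{lem:limit}\hspace{0mm}
\begin{enumerate}
\item In every local coordinate, $v(L_i)\geq-i\hgt(v)$. Conversely, if $c\geq0$, $v(L_i)\geq-ic$ for all $i$, and $v(\Delta)=-mnc$, then $\hgt(v)\leq c$.
\item Let $\hgt(v)>0$ and, after a finite extension of $F$, choose $\hbar$ with $v(\hbar)=\hgt(v)$. Then the reductions of $\hbar^ia_i\,dt^i$ and $\hbar^ib_i\,dt^i$ are regular, and they define a point $(P,Q)\in\B\setminus\{0\}$. The point \eqref{eq:rescale} of $\bY$ specializes to a point of $\bY_0$ which, with a suitable $P_0\in\B_r$, lies over $(P,Q)$.
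\end{enumerate}
\end{lemma}
\begin{proof}
(1) Differentiation does not decrease $v$, so the first claim follows from $L=\widehat Q^{-1}\widehat P$. The converse follows from \eqref{eq:hankel}, Cramer's rule for \eqref{eq:cramer}, and $\widehat P=\widehat QL$.

(2) Let $R$ be the valuation ring. At the generic point of the special fiber of $X_R$, consider the lattice in $V$ spanned by $(\hbar\nabla)^j\xi$ for $j<n$. It is stable under $\hbar\nabla$, because the $\hbar^ib_i$ are integral. It defines a reflexive, hence locally free, extension of $V$ to the regular surface $X_R$.

The operator $\hbar\nabla$ and the section $\xi$ are regular in codimension one, hence everywhere. So is $\hbar^{r+1}\eta$, since its pairing with $(\hbar\nabla)^j\xi$ is $\hbar^{r+1+j}h_{j0}$, which is integral by (1). We obtain an $R$-point of $\bY$. The reduced Higgs field has characteristic polynomial $Q$, so $Q$ has regular coefficients.

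By (1), the $\hbar^iL_i$ are regular on $X_R$. Their reductions are the coefficients of $P/Q$. Hence $P$ is regular, and the polynomial part of $P/Q$ is the required $P_0$. Finally, $(P,Q)$ is not the origin, by the definition of $\hgt(v)$.
\end{proof}

\subsection{Compactification}
For a Cartier divisor $H$ on a projective model of $F$, we write $v(H)$ for the valuation of a local equation of $H$ at the center of $v$.

\begin{proposition}\label{prop:compact}
Let $\Gamma\subset\Op$ be an irreducible closed subvariety of dimension $d>0$. There is a normal projective variety $\overline\Gamma$ with function field $F=\C(\Gamma)$, and an effective nef and big $\mathbb Q$-divisor $H$ with $m!H$ Cartier, such that:
\begin{enumerate}
\item $v(H)=\hgt(v)$ for every discrete valuation $v$ of $F/\C$;
\item for each component $E$ of $H$, the limit of Lemma \ref{lem:limit} for the valuation $v_E$ defines a morphism $E\to\mathbb P(\B)$, and $H|_E$ is the pullback of $\cO(1)$;
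\item for at least one $E$, the image has dimension $d-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the coordinate $t$, the poles of $a_i$ and $b_i$ are bounded by $D+D_\infty$, where $D_\infty$ depends only on $t$. Enlarge $D_\infty$ so that the spaces $H^0(\cO(D+D_\infty))$ form a vector bundle on $\Sym^kX$ containing the $H^0(\omega^i)$, $i\leq m$, as constant subbundles. Form the weighted projective bundle over $\Sym^kX$ with a scalar coordinate $\hbar$ of weight $1$ and with coordinates $a_i,b_i$ of weight $i$ in this vector bundle.

Let $\overline\Gamma$ be the normalization of the closure of the $F$-point $(D;1,a_i,b_i)$ given by the generic point of $\Gamma$. Its function field is $F$, since $L=\widehat Q^{-1}\widehat P$. Let $H$ be the divisor $\hbar=0$. Then (1) holds by construction.

By Lemma \ref{lem:limit}(2), each $E$ maps into $\mathbb P(\B)\times\Sym^kX$, which gives (2). So $H$ is nef on its own support, and hence nef. By Lemma \ref{lem:limit}(1), the functions on $\Opb$ are sections of multiples of $H$. They generate $F$, so $H$ is big. By \cite[Theorem 2.2.16]{La},
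\begin{equation}\label{eq:degree}
0<H^d=\sum_E\hgt(v_E)\,(H|_E)^{d-1},
\end{equation}
and (3) follows.
\end{proof}

\begin{theorem}\label{thm:normal}
$\Op$ is an irreducible normal local complete intersection of dimension $\delta$.
\end{theorem}
\begin{proof}
Lemma \ref{lem:dim} and Proposition \ref{prop:compact}(3) show that every component has dimension exactly $\delta$. So $\Op$ is a local complete intersection. Put $\delta'=\dim Y=\delta-\dim\B_r$.

Let $\Gamma\subset\Op$ be irreducible of dimension $\delta$ or $\delta-1$. For $E$ as in Proposition \ref{prop:compact}(3), the limit $(P,Q)$ lies in $\B^\flat$. Let $y_0\in\bY_0$ be the corresponding specialization. By Lemma \ref{lem:classical}, $\bY_0$ is smooth of dimension $\delta'$ at $y_0$. It is cut out in $\bY$ by one equation. On the other hand, $y_0$ lies in the closure of a component of $\Gm\times Y$, which has dimension $\delta'+1$. Hence $\bY$ is smooth at $y_0$, and $\Op$ is smooth at the generic point of $\Gamma$. By Serre's criterion, $\Op$ is normal.

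Now let $\Gamma=\cP\times\Gamma'$ be a component. Then $(P,Q)\in\B^\sharp$. So $y_0$ lies in the image $U\subset\bY_0$ of $\B^\sharp_k$, which is open and irreducible. Near $y_0$, the closure of $\Gm\times\Gamma'$ is all of $\bY$, so this closure contains $U$ and $\bY$ is smooth at the generic point of $U$. Only one component of $\bY$ passes through a smooth point. Hence $\Gamma$ is unique.
\end{proof}

Take $\Gamma=\Op$ in Proposition \ref{prop:compact}. For $l$ divisible by $m!$, set $B_l=H^0(\overline\Gamma,lH)$.

\begin{proposition}\label{prop:lower}
We have $B_l\subset\cO(\Op)$ and $\dim B_l\geq(N\beta+o(1))\,l^\delta/\delta!$.
\end{proposition}
\begin{proof}
If $v$ is the valuation of a prime divisor of $\Op$, then $v(L_i)\geq0$ and $v(\Delta)=0$. So $\hgt(v)=0$ by Lemma \ref{lem:limit}(1), and the inclusion follows from normality.

Choose $E$ dominating $\mathbb P(\B)$. The limit of $\hbar a_1$ is then non-zero, so $\hgt(v_E)=-v_E(a_1)$ is a positive integer. The morphism $E\to\Sym^kX$ sends the generic point to the specialization of $D$. By Lemma \ref{lem:classical}, this is the image of a $k$-element subset of $Z$. So $E\to\mathbb P(\B)$ has degree at least $N$, by Lemma \ref{lem:spectral}(2).

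All terms in \eqref{eq:degree} are non-negative, and therefore $H^\delta\geq N\beta$. The estimate is now the asymptotic Riemann--Roch formula for a nef divisor \cite[Corollary 1.4.41]{La}.
\end{proof}

\section{Differential operators on the moduli stack}\label{sec:diff}

\subsection{Stable bundles}\label{sec:moduli}
Fix degrees $d_0,d_1$ and put $e=md_1-nd_0$. In the product of the moduli spaces of stable bundles of types $(m,d_0)$ and $(n,d_1)$, let $M$ be the open set of pairs $(E_0,E_1)$ with
\[
\Hom(E_0,E_1)=\Hom(E_1,E_0)=0.
\]
We assume that its complement has codimension at least two. This always holds for equal slopes, where the complement is empty or the diagonal.

Let $\cM$ be the superstack of bundles $\cE$ of rank $m|n$ on $X$ whose reduction $E_0\oplus\Pi E_1$ lies in $M$. Its points have automorphism group $T=\Gm\times\Gm$. Write $\lambda(\mathcal F)=\Ber R\Gamma(X,\mathcal F\otimes\omega^{1/2})$, regard $\Ber\cE$ as an even line bundle, and set
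\[
\cL=\lambda(\cE)^{r}\otimes\lambda(\Ber\cE)^{-1},\qquad A=\Gamma(\cM,\cD_\cL).
\]
We shall see in \S\ref{sec:main} that $\cL$ has critical level. Differential operators on a stack are understood as in \cite[\S1]{BD}. We now describe them in charts.

Let $S\to M$ be \'etale, with $S$ affine and small enough. Choose \v Cech representatives $\alpha_i$ and $\alpha'_j$ for bases of $H^1(E_0^*\otimes E_1)$ and $H^1(E_1^*\otimes E_0)$, with respect to a cover of $X$ by two affine sets. Let
\[
\Lambda=\textstyle\bigwedge(\theta_1,\dots,\theta_{k-e},\theta'_1,\dots,\theta'_{k+e}),\qquad\bS=S\times\Spec\Lambda.
\]
Regluing $E_0\oplus\Pi E_1$ by $1+\sum\theta_i\alpha_i+\sum\theta'_j\alpha'_j$ gives a $T$-equivariant family over $\bS$. Its Kodaira--Spencer map is bijective, so $[\bS/T]\to\cM$ is \'etale. Any two such charts are \'etale locally isomorphic, compatibly with the action of $T$.

The torus acts through the character $z_0/z_1$. The $\theta_i$ have weight $1$ and the $\theta_j'$ have weight $-1$. Since $\chi(E_i\otimes\omega^{1/2})=d_i$, a homogeneous local frame of $\cL$ has weight $e$. Let $\Lambda^0\subset\Lambda$ be the subspace of weight $-e$, which corresponds to invariant sections of $\cL$. The differential operators on $[\bS/T]$ are the $T$-invariant ones on $\bS$ modulo the action of $\operatorname{Lie}T$. Since $\cD_\bS=\cD_S\otimes\End\Lambda$, they form the algebra
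\[
\cD(S)=\cD_S\otimes\End\Lambda^0.
\]
These algebras glue to a sheaf $\cD$ on $M$, and $A=\Gamma(M,\cD)$.

\subsection{Filtration}
Give even and odd functions on $\bS$ the degrees $0$ and $-\frac12$. Give even and odd first order operators on $\cL$ the degrees $1$ and $\frac12$. Let $F_\bullet$ be the multiplicative filtration that they generate. It does not depend on coordinates. In coordinates, vector fields on $S$ have degree $1$, the odd variables have degree $-\frac12$, and their derivatives have degree $\frac12$.

Invariant operators have integral degrees. We obtain an exhaustive filtration of $\cD$ and of $A$ which is bounded below, and we write $\ord$ for the resulting order. An even operator of usual order at most $i$ lies in $F_i$. Its class in $\gr_i$ is a scalar, namely the restriction of its principal symbol to $T^*S$.

\begin{lemma}\label{lem:symbols}
The sheaf $\gr\cD$ is the direct image of the algebra $\End(\bigwedge^k\cW)$ on $T^*M$. Here $\cW$ is the vector bundle of rank $2k$, defined locally up to a line bundle, whose fiber at $(E_0,\phi_0,E_1,\phi_1)$ is dual to
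\[
\mathbb H^1\bigl(E_0^*\otimes E_1\xrightarrow{\,[\phi,\,\cdot\,]\,}E_0^*\otimes E_1\otimes\omega\bigr).
\]
\end{lemma}
\begin{proof}
In coordinates, $\gr\cD_\bS=\cO(T^*S)\otimes\End\Lambda$. The classes of odd functions and of odd first order operators depend only on the linear parts of their symbols along $T^*S\subset T^*\bS$. So $\gr\cD_\bS$ is canonically the Clifford algebra of the conormal bundle of $T^*S$, with the form given by the Poisson bracket.

Let $\cW$ be the weight one part of this bundle, spanned by the $\theta_i$ and $\pd/\pd\theta'_j$. The spinor module is $\bigwedge\cW$. It is generated by the section $\theta'_1\cdots\theta'_{k+e}$ of $\cL$, which has weight $-k$. Its weight zero part is thus $\bigwedge^k\cW$.

By Serre duality, the zero locus of the moment map in $T^*\bS$ parametrizes Higgs fields on the bundles of the family. The moment map is quadratic in the odd variables. So the normal space to $T^*S$ is the space of odd first order deformations of the Higgs bundle. Its part of weight $-1$ is the stated hypercohomology.
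\end{proof}

We use two standard facts about the Hitchin map $\mathsf h\colon T^*M\to\B$ for $g\geq3$; see \cite{Hi,BNR}, \cite[\S II]{Fa} and \cite[\S2.2]{BD}. First, $\mathsf h$ is flat. Second, its general fiber is an open subset of a component of $\Pic(\Sigma_P)\times\Pic(\Sigma_Q)$, with complement of codimension at least two. Both facts survive the removal of the pairs outside $M$. We shrink $\B^\sharp$ so that the second holds over it.

The image of $\mathsf h$ is open, conic and contains the origin. So $\mathsf h$ is faithfully flat, and it follows that $\cO(T^*M)=\cO(\B)$.

\begin{proposition}\label{prop:upper}
The algebra $\gr A$ is a domain, and $\dim F_lA\leq(N\beta+o(1))\,l^\delta/\delta!$.
\end{proposition}
\begin{proof}
We have $\gr A\subset\mathcal R:=\Gamma(T^*M,\End\bigwedge^k\cW)$. Consider a fiber over $\B^\sharp$, with points $(\cN_0,\cN_1)\in\Pic(\Sigma_P)\times\Pic(\Sigma_Q)$. The map $[\phi,\cdot]$ is injective, and its cokernel has one summand of length one for each $q\in Z$. Up to constant lines,
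\[
\cW=\bigoplus_{q\in Z}\cW_q,\qquad \cW_q=\cN_0|_q\otimes\cN_1^{-1}|_q.
\]
Hence $\bigwedge^k\cW$ is a sum of line bundles indexed by the $k$-element subsets of $Z$. The ratio of two of them is algebraically trivial. It is non-trivial by Lemma \ref{lem:spectral}(2) and the autoduality of the Jacobian of $\Sigma_Q$. So it has no sections, even after removing a subset of codimension two.

An element of $\mathcal R$ therefore acts on each summand by a scalar. This embeds $\mathcal R$ in the domain $\cO(\B^\sharp_k)$. The characteristic polynomial of an element of $\mathcal R$ has coefficients in $\cO(T^*M)=\cO(\B)$. Thus $\mathcal R$ lies in the integral closure of $\cO(\B)$ in a field extension of degree $N$. It is then a finitely generated graded $\cO(\B)$-module of rank at most $N$, which gives the estimate.
\end{proof}

\begin{lemma}\label{lem:division}
Let $\Phi_1,\Phi_2\in A$ commute, and suppose that their symbols are coprime elements of $\cO(\B)$. If $\Psi\in A$ and $\Phi_2\Psi\in\Phi_1A$, then $\Psi\in\Phi_1A$.
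\end{lemma}
\begin{proof}
The quotient is unique if it exists, so we may work in $\cD(S)$. By flatness of $\mathsf h$, the two symbols form a regular sequence on the locally free $\cO(T^*S)$-module $\gr\cD(S)$. Hence the symbol of $\Psi$ is divisible by that of $\Phi_1$. Subtracting an element of $\Phi_1\cD(S)$ lowers the order of $\Psi$ and preserves the hypothesis. The process ends because the filtration is bounded below.
\end{proof}

\section{Segal--Sugawara vectors}\label{sec:local}

\subsection{Harish-Chandra homomorphism}
Let $\g=\gl_{m|n}=\n_-\oplus\h\oplus\n_+$ be the standard triangular decomposition. Put $u_i=e_{ii}$ for $i\leq m$ and $u_i=-e_{ii}$ for $i>m$. Let $\V$ be the vacuum module at the critical level
\[
\kappa_c(y,y')=\str(y)\str(y')-r\str(yy'),
\]
and let $\cent=\V^{\g[[t]]}$ be its center. We write $y[j]=yt^j$. The Lie algebra $\Der\cO=\C[[t]]\pd_t$ acts on $\V$ and on $\cent$, and we set $\ell_q=-t^{q+1}\pd_t$. Let
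\[
\chi\colon\V^\h\to\pi=S(t^{-1}\h[t^{-1}])
\]
be the projection along $t^{-1}\n_-[t^{-1}]\V$. The Weyl vector $\rho$ takes the values
\[
\rho_i:=\rho(u_i)=\nu-i\quad(i\leq m),\qquad\rho_{m+j}=j-\tfrac12(m+n+1).
\]
We regard $\pi$ as the ring of functions on tuples of connections $\pd+u_i(t)$ on $\omega^{\rho_i}$ over the disc, where $u_i(t)=\sum_{j\geq1}u_i[-j]t^{j-1}$. Thus $\ell_q$ acts as the derivation which sends $u_i[-j]$ to $ju_i[q-j]$ if $j>q$, to $-q(q+1)\rho_i$ if $j=q$, and to $0$ if $j<q$.

\begin{lemma}\label{lem:HC}
The map $\chi\colon\cent\to\pi$ is an injective $\Der\cO$-equivariant algebra homomorphism.
\end{lemma}
\begin{proof}
The symbol of an element of $\cent$ is an invariant function on $\g[[t]]$. On each jet level, the action map $\GL(m|n)[[t]]\times\h[[t]]\to\g[[t]]$ is smooth at the regular elements of $\h$. So a non-zero symbol has a non-zero restriction to $\h[[t]]$. This proves injectivity.

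For equivariance we pass through a BRST complex, as in \cite[\S5]{AN}. Let $C$ be the BRST complex of $\V$ for $\n_-$ with the zero character, with ghosts $b_\alpha$ and $c_\alpha$ of conformal weights $1$ and $0$. Its differential commutes with $\Der\cO$. For $y\in\h$, let $\hat y$ be the sum of $y$ and the corresponding ghost current. These currents are closed, they commute at the critical level, and
\[
[\ell_q,\hat y[j]]=-j\,\hat y[q+j]-q(q+1)\rho(y)\,\delta_{q+j,0}.
\]
So they generate a copy $\hat\pi$ of $\pi$, with the action described above.

The complex $C$ is a tensor product of two subcomplexes \cite[\S4]{KW}, \cite[\S15.2]{FB}. The first is generated by the $b_\alpha$ and their differentials, and has cohomology $\C$. The second is generated by $\hat\pi$, the modified currents of $\n_+$ and the $c_\alpha$. The generators of the last two kinds have positive roots as $\h$-weights. So the cohomology of $C$ in weight zero is $\hat\pi$. Taking classes gives an equivariant homomorphism $\psi\colon\cent\to\hat\pi$.

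Consider the map $C\to\V/t^{-1}\n_-[t^{-1}]\V$ which discards all monomials containing ghosts. It kills coboundaries, since the only ghost-free terms of the differential have the form $y[-j]w$ with $y\in\n_-$ and $j>0$. It sends a monomial in the $\hat y[-j]$ to the same monomial in the $y[-j]$. Hence $\psi=\chi$.
\end{proof}

\subsection{Quantum Berezinian}
Let $\tau$ be the translation operator, and let $\mathsf E$ be the matrix with entries $\delta_{ij}\tau+(-1)^{\bar\imath}e_{ij}[-1]$, where $\bar\imath$ is the parity of $i$. We use two results of \cite[\S\S2--3]{MR}. The coefficients of $\Ber(1+z\mathsf E)$, expanded in $z$ and $\tau$, lie in $\cent$. Moreover,
\[
\Ber(1+z\mathsf E)=\mathsf d_1\cdots\mathsf d_m\,\mathsf d_{m+1}^{-1}\cdots\mathsf d_{m+n}^{-1},
\]
where $\mathsf d_i$ is the $(i,i)$ quasideterminant of the upper left $i\times i$ block of $1+z\mathsf E$. Let $s_i\in\cent$ be the coefficient of $z^i\tau^0$, and form the operator $\mathsf S=\sum_{i\geq0}s_i\pd^{r-i}$ over the differential algebra $\cent$.

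\begin{proposition}\label{prop:local}\hspace{0mm}
\begin{enumerate}
\item $\Der\cO$ acts on the $s_i$ as on the coefficients of an operator $\omega^{1-\nu}\to\omega^\nu$.
\item The minors of size $n+1$ of the matrix $(\res\pd^i\mathsf S\pd^j)$ vanish.
\item The vector $s_i$ has PBW degree at most $i$. Its symbol in degree $i$ restricts on $\gl_m\oplus\gl_n$ to the coefficient of $p^{r-i}$ in $\det(p+\phi_0)/\det(p+\phi_1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apart from the diagonal entry, every term of $\mathsf d_i$ begins with an entry below the diagonal. So $\chi(\mathsf d_i)=1+z(\tau+u_i)$, where $u_i$ stands for $u_i[-1]$. The substitution $\pd\mapsto z^{-1}+\tau$ is a ring homomorphism on pseudo-differential operators, and the $\tau$-free term of $z^r(z^{-1}+\tau)^{r-i}$ is $z^i$. It follows that
\[
\chi(\mathsf S)=(\pd+u_1)\cdots(\pd+u_m)(\pd+u_{m+1})^{-1}\cdots(\pd+u_{m+n})^{-1}.
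\]
By the values of the $\rho_i$, the factors compose to an operator $\omega^{1-\nu}\to\omega^\nu$. It has the form $A_1A_2^{-1}$ with $A_1$ differential and $A_2$ monic differential of order $n$. Dividing $\pd^j$ by $A_2$ expresses every column of its matrix $(h_{ij})$ through the first $n$ columns. Lemma \ref{lem:HC} now gives (1) and (2).

For (3), note that $s_i$ has conformal weight $i$. Its symbol in degree $i$ is therefore an invariant polynomial on $\g$, and the displayed formula gives its restriction to $\h$.
\end{proof}

\section{Global differential operators}\label{sec:main}

\subsection{Quantum Hamiltonians}
For $(P,Q)\in\B$, write $P/Q=\sum_{i\geq0}c_ip^{r-i}$ with $c_i\in H^0(\omega^i)$.

\begin{proposition}\label{prop:global}
The center $\cent$ maps onto a commutative subalgebra $\cZ\subset A$, and $\mathsf S$ defines a point $\bL\in\Opb(\cZ)$. For $x\in X$, the operator $\bL_i(x)$ lies in $F_iA$ and has symbol $c_i(x)$.
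\end{proposition}
\begin{proof}
We follow the construction of \cite[\S\S1.2, 2.8]{BD}. Let $\widehat X$ parametrize points $x$ with a formal coordinate $t$ and a square root of $dt$. Let $\widehat\cM\to\widehat X\times\cM$ parametrize trivializations of $\cE$ on the disc at $x$. The Lie superalgebra $\Der\cO\ltimes\g((t))$ acts on $\widehat\cM$, with $\g((t))$ acting by regluing. The subalgebra $\Der\cO\ltimes\g[[t]]$ acts along the fibers over $\cM$.

The pullback of $\lambda(\cE)$ comes from the Berezinian line bundle on the super Sato Grassmannian of $\C^{m|n}((t))\,dt^{1/2}$. The central extension defined by the supertrace cocycle acts on that bundle \cite[Proposition 4.15]{Ma}. On $\g((t))$ this gives the level $-\str(yy')$. Since we use half-densities, the cocycle vanishes between $\Der\cO$ and $\g((t))$. In the same way, $\lambda(\Ber\cE)$ has level $-\str(y)\str(y')$. Hence $\Der\cO\ltimes\widehat\g$ acts on $\cL$ at level $\kappa_c$. The subalgebra $\Der\cO\ltimes\g[[t]]$ preserves the lattice $\C^{m|n}[[t]]\,dt^{1/2}$, so it acts in the tautological way.

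Let $\sigma$ be a local section of $\cL$ on $\cM$. Its pullback is killed by $\Der\cO\ltimes\g[[t]]$, so $w\mapsto w\sigma$ is an equivariant map from $\V$ to sections on $\widehat\cM$. For $w\in\cent$, the section $w\sigma$ descends to $\widehat X\times\cM$. We obtain a $\Der\cO$-equivariant algebra homomorphism
\[
\cent\to\cO(\widehat X)\otimes A.
\]
Its image at one point of $\widehat X$ is commutative. By equivariance, this image contains all Taylor coefficients at that point of the $A$-valued functions so obtained. Since $\widehat X$ is connected, the image is the same subalgebra $\cZ$ at every point. By Proposition \ref{prop:local}(1) and (2), the images of the $s_i$ define a point $\bL\in\Opb(\cZ)$.

Identify cotangent vectors with Higgs fields so that $y\in\g((t))$ has symbol $\Res\str(y\phi)$, and normalize the Hitchin map by $P=\det(p+\phi_0)$ and $Q=\det(p+\phi_1)$. On a chart, a vector of PBW degree at most $i$ acts by an invariant operator of usual order at most $i$. Its principal symbol on $T^*S$ is the symbol of the vector evaluated at $\phi$. The last assertion now follows from Proposition \ref{prop:local}(3).
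\end{proof}

By \eqref{eq:hankel}, the operator $\Delta(\bL)(x)$ has order $mn$. Its symbol is the Hankel determinant
\[
\det(c_{r+1+i+j}(x))_{0\leq i,j<n}=\pm\Res(P,Q)(x),
\]
where $\Res(P,Q)$ is the classical resultant.

\subsection{The isomorphism}

\begin{theorem}\label{thm:main}
Evaluation at $\bL$ extends uniquely to an isomorphism of algebras
\[
\iota\colon\cO(\Op)\xrightarrow{\ \simeq\ }A=\Gamma(\cM,\cD_\cL).
\]
\end{theorem}
\begin{proof}
\emph{Construction of $\iota$.} Let $\Delta_j=\Delta(\bL)(x_j)$ for $j=1,2$. By \eqref{eq:twopoints}, their symbols are non-zero polynomials in independent variables, so they are coprime. Let $f\in\cO(\Op)$. For large $c$, the function $\Delta(x_j)^cf$ is the restriction of some $f_j\in\cO(\Opb)$. The element $\Delta(x_2)^cf_1-\Delta(x_1)^cf_2$ is killed by a power of $\Delta(x_1)$. Since $A$ is a domain,
\[
\Delta_2^c\,f_1(\bL)=\Delta_1^c\,f_2(\bL).
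\]
By Lemma \ref{lem:division}, there is a unique $\iota(f)\in A$ with $\Delta_1^c\,\iota(f)=f_1(\bL)$. Cancelling powers of $\Delta_1$ shows that $\iota(f)$ does not depend on the choices, that it commutes with $\cZ$, and that $\iota$ is the unique homomorphism extending evaluation at $\bL$.

\emph{Injectivity.} A coprime pair $(P,Q)$ is determined by $P/Q$. So we can choose $\delta$ algebraically independent functions among the $c_i(x)$, and the corresponding operators $\bL_i(x)$ are algebraically independent. By Theorem \ref{thm:normal}, $\cO(\Op)$ is a domain of transcendence degree $\delta$. Hence $\iota$ is injective. We write $B$ for its image and $K=\C(\Op)$.

\emph{Comparison of filtrations.} Since $\gr A$ is a domain, $-\ord$ extends from $B$ to a discrete valuation $w$ of $K$. It satisfies $w(L_i)\geq-i$ and $w(\Delta)=-mn$. So $w(H)=\hgt(w)\leq1$ by Lemma \ref{lem:limit}(1). A section $f\in B_l$ thus satisfies $w(f)\geq-l$, which means $B_l\subset F_lA$. Propositions \ref{prop:lower} and \ref{prop:upper} now give
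\begin{equation}\label{eq:growth}
\dim B_l\sim N\beta\,l^\delta/\delta!,\qquad\dim F_lA/B_l=o(l^\delta)
\end{equation}
as $l\to\infty$ through multiples of $m!$.

\emph{Surjectivity.} Let $\Phi\in A$, and choose a positive multiple $c$ of $m!$ with $\Phi\in F_cA$. If $B\Phi\cap B=0$, then $F_lA$ contains $B_l\oplus B_{l-c}\Phi$, which contradicts \eqref{eq:growth}. So $f\Phi\in B$ for some non-zero $f\in B$. Cancelling $f$, we see that $\Phi$ commutes with $B$ and that $B[\Phi]$ embeds in $K$.

Suppose that $\Phi\notin B$. Since $\Op$ is normal, $\Phi$ has a pole along a prime divisor $\Gamma\subset\Op$. Choose $\delta-1$ elements of $B$ whose restrictions to $\Gamma$ are algebraically independent. Let $C_l$ be the span of the monomials in them of order at most $l/2$. Then $\dim C_l\geq\varepsilon l^{\delta-1}$ for some $\varepsilon>0$ and all large $l$, and no non-zero element of $C_l$ vanishes on $\Gamma$. Comparing orders of poles along $\Gamma$, we find that the sum
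\[
B_l+\sum_{1\leq j\leq l/2c}C_l\,\Phi^j\subset F_lA
\]
is direct. This contradicts \eqref{eq:growth} again. Hence $A=B$.
\end{proof}

\begin{corollary}
The algebra $A$ is a commutative integrally closed domain of transcendence degree $\dim M$, and it does not depend on the degrees $d_0,d_1$ allowed in \S\ref{sec:moduli}. For every $x\in X$,
\[
A[\Delta(\bL)(x)^{-1}]=\cZ[\Delta(\bL)(x)^{-1}]\simeq\cO(\Op_x).
\]
\end{corollary}

\section{The case of $\GL(1|1)$}

The localization in the last corollary cannot be omitted.

\begin{proposition}\label{prop:quartic}
If $m=n=1$ and $X$ is a smooth plane quartic, then $\cZ\neq A$.
\end{proposition}
\begin{proof}
By \cite[Theorem A]{MM}, the $s_i$ and their derivatives generate $\cent$. So $\cZ$ is the image of $\cO(\Opb)$ in $\cO(\Op)$. Both rings are graded by the scaling of $L-1=\xi\nabla^{-1}\eta$. We compare their parts of degree one.

Let $J^\natural\to J$ be the affine bundle of connections over the Jacobian. It has only constant regular functions. Let $\Theta\subset J$ be the theta divisor, which is smooth in our case, and let $\Theta^\natural$ be its preimage. Over $\Theta$, the lines $H^0(V\otimes\omega^{1/2})\otimes H^0(V^*\otimes\omega^{1/2})$ form the bundle $\cO(-\Theta)$. By Proposition \ref{prop:flat}, $\Op$ is the complement of the zero section in the pullback of this bundle to $\Theta^\natural$. So the functions of degree one form the space $H^0(\Theta^\natural,\cO(\Theta))$.

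Consider the sections of $\cO(\Theta)$ on $J^\natural$ which have degree at most $j$ in the connection. They are the sections of an iterated extension of $\binom{j+3}{3}$ copies of $\cO_J(\Theta)$. Since $h^0(\cO_J(\Theta))=1$ and $h^1(\cO_J(\Theta))=0$, they form a space of dimension $\binom{j+3}{3}$. Only the multiples of the theta function vanish on $\Theta^\natural$. So the degree one part of $A$ grows at least cubically in $j$.

The degree one part of $\cZ$ consists of linear functionals in $L-1$. A functional which involves $L_i$ but no later coefficient has a non-zero leading part in $H^0(\omega^i)^*$. If the connection is shifted by $\alpha\in H^0(\omega)$, the top term of $L_i$ in $\alpha$ is $\pm\xi\eta\,\alpha^{i-1}$. These products span $H^0(\omega^i)$ by Max Noether's theorem. So the functional has degree exactly $i-1$ in the connection. The elements of degree at most $j$ in the connection thus form a space of dimension at most $\sum_{i\leq j+1}h^0(\omega^i)$, which is quadratic in $j$.
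\end{proof}

\begin{thebibliography}{HMVY}

\bibitem[A]{A} D.~Adamovi\'c, \emph{A note on the affine vertex algebra associated to $\gl(1|1)$ at the critical level and its generalizations}, Rad Hrvat. Akad. Znan. Umjet. Mat. Znan. 21 (2017).

\bibitem[AFN]{AFN} D.~Adamovi\'c, B.~Feigin, S.~Nakatsuka, \emph{Center of the affine $\gl_{n|1}$ at the critical level and pseudo-differential operators}, arXiv:2601.21850.

\bibitem[AN]{AN} D.~Adamovi\'c, S.~Nakatsuka, \emph{Center of affine $\mathfrak{sl}_{2|1}$ at the critical level}, arXiv:2412.04895.

\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem[BNR]{BNR} A.~Beauville, M.~S.~Narasimhan, S.~Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

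\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem[FB]{FB} E.~Frenkel, D.~Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[Hi]{Hi} N.~Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).

\bibitem[HMVY]{HMVY} C.~Huang, E.~Mukhin, B.~Vicedo, C.~Young, \emph{The solutions of $\gl_{M|N}$ Bethe ansatz equation and rational pseudodifferential operators}, Selecta Math. 25 (2019).

\bibitem[KW]{KW} V.~Kac, M.~Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004).

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

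\bibitem[Ma]{Ma} K.~A.~Maxwell, \emph{The super Mumford form and Sato Grassmannian}, arXiv:2002.06625.

\bibitem[MM]{MM} A.~Molev, E.~Mukhin, \emph{Invariants of the vacuum module associated with the Lie superalgebra $\gl(1|1)$}, J. Phys. A 48 (2015), arXiv:1502.03511.

\bibitem[MR]{MR} A.~Molev, E.~Ragoucy, \emph{The MacMahon Master Theorem for right quantum superalgebras and higher Sugawara operators for $\widehat{\gl}(m|n)$}, Mosc. Math. J. 14 (2014), corrected version arXiv:0911.3447v4.

\bibitem[Si]{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem[Z]{Z} A.~Zeitlin, \emph{On $GL(1|1)$ Higgs bundles}, arXiv:2512.23909.

\end{thebibliography}

\end{document}
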